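\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title{A power-law upper bound for sandpile avalanches on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adding one grain to the stationary abelian sandpile on $\Z^2$ causes a sequence of topplings called an \emph{avalanche}. We prove that the avalanche travels farther than $M$ with probability at most $CM^{-\alpha}$, for some $\alpha>0$. With the known lower bound, this places the tail of the radius between two powers of $M$.
\end{abstract}

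\maketitle

\section{Introduction}

A \emph{sandpile} on a finite box $V\subset\Z^2$ assigns a number of grains to each vertex. A vertex with at least four grains \emph{topples}, sending one grain to each neighbor, and grains that leave $V$ are lost. If grains are added at random vertices and all topplings are carried out, the stationary law is uniform on the \emph{recurrent} sandpiles \cite{Dhar}. As $V$ grows, this law converges to a measure $\nu$ \cite{AJ}. The topplings caused by one more grain at the origin form an \emph{avalanche}.

Bak, Tang and Wiesenfeld \cite{BTW} introduced the model and observed numerically that avalanches obey power laws. Tail exponents are now known in dimensions $d\ge5$ \cite{Hut} and have been announced for $d=3$ \cite{LLS}. In the plane, Bhupatiraju, Hanson and J\'arai \cite{BHJ} proved that the radius exceeds $M$ with probability at least $M^{-3/4+o(1)}$. Bou-Rabee \cite{BR} recently showed that planar avalanches are finite, with the upper bound $C(\log M)^{-a}$.

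Here we prove a polynomial upper bound. Our exponent is small and not explicit, and the true exponent remains unknown. An avalanche is a sequence of waves \cite{IKP}. We construct a statistic that distinguishes large waves from last waves but hardly changes during one wave. It is computed from noisy observations of a local pattern, which we call a diode.

As in \cite{BR}, we count transitions between waves, and our reduction of the radius to the toppling of one vertex comes from there. Diodes turn the lattice into a directed graph, where we use the bijections of Chebikin and Pylyavskyy \cite{CP}. The walls of a diode are minimal configurations in the sense of \cite{JW}. We also borrow Stein's integration by parts \cite{Stein}, the exchange of two samples from disagreement percolation \cite{Berg}, the differential inequalities of Aizenman and Grimmett \cite{AG}, and the classical three-circles iteration for harmonic functions.

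\section{A power law for avalanches}\label{mainsec}

Write $|x|$ for the maximum norm, $B(x,R)$ for the box of radius $R$ about $x$, and $B(R)$ when the center is clear. Let $\rad$ be the largest norm of a vertex that topples. Positive constants $c,C$ may change from line to line.

\begin{theorem}\label{main}
There are $\alpha>0$ and $C$ such that $\nu(\rad>M)\le CM^{-\alpha}$ for all $M\ge1$.
\end{theorem}

Fix a large integer $r$, and put $z=(r,0)$, $L=r^{60}$ and $V=B(0,L)$. Merge the complement of $V$ into a sink $s$, and let $\nu_L$ be the stationary law. Most of the work is to show that
\begin{equation}\label{goal}
\nu_L(z\text{ topples})\le r^{-c}.
\end{equation}

Consider a digraph with two roots $0,s$ and an integer $b(x)\ge0$ at each other vertex. A \emph{fire} starts at some of the roots, and a non-root $x$ burns once more than $b(x)$ arcs lead from $x$ to burnt vertices. If the fire from both roots burns everything, $b$ is a \emph{parking function}. Let $W(b)$ be the set burnt from $0$ alone. A \emph{forest} $F$ chooses an outgoing arc, or \emph{arrow}, at each non-root, without cycles. Let $W(F)$ be the component of $0$. Then
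\begin{equation}\label{count}
\#\{b:W(b)=A\}=\#\{F:W(F)=A\}\quad\text{for every }A.
\end{equation}
Indeed, suppose that the vertices of each rooted subtree of a digraph are ordered, with parents before children and compatibly with inclusion. By \cite[Theorem 2.1]{CP}, counting at each vertex the arcs that precede its arrow is a bijection from spanning trees to parking functions. Apply this with an added arc $s\to0$, placing $s$ and its descendants last and otherwise ordering by depth and label.

Let $\mathcal P$ be the set of parking functions of the lattice $V\cup\{s\}$. Let $m$ be counting measure, on $\mathcal P$ or on forests, divided by the number of spanning trees. Its total mass is the resistance between $0$ and $s$, which is $O(\log r)$.

Encode $b\in\mathcal P$ by the pair $(W,\gamma)$, where $W=W(b)$ and $\gamma$ is obtained from $b$ by subtracting, at each $x\notin W$, the number of arcs from $x$ to $W$. The pairs that arise are those for which $\gamma\ge0$ burns everything after the arcs between $W$ and $W^c$ are deleted. We call them \emph{admissible}. This condition is symmetric in the roots. Decoding the pair with the roles of $0$ and $s$ exchanged therefore defines a permutation $T$ of $\mathcal P$. Let $\mathcal L$ be the set of $b$ for which $W(b)$ misses a neighbor of $0$.

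\begin{lemma}\label{flux}
For every $\psi:\mathcal P\to\mathbb R$ and $t>0$,
\[
\nu_L(z\text{ topples})\le m(\mathcal L,\ \psi>t)+m(z\in W,\ \psi\le2t)+\frac1t\int|\psi\circ T-\psi|\,dm.
\]
\end{lemma}

\begin{proof}
Let $b(x)$ be $3$ minus the number of grains at $x$. By the burning test \cite{Dhar}, recurrent sandpiles with three grains at $0$ correspond to the $b\in\mathcal P$ whose fire from $s$ reaches a neighbor of $0$. These form the set $T\mathcal L$. A wave topples $0$ once and stabilizes the other vertices. It topples exactly $W(b)$, replaces $b$ by $Tb$, and leaves $0$ unstable unless $b\in\mathcal L$. Thus avalanches are disjoint orbit segments, each running from $T\mathcal L$ to the next visit to $\mathcal L$. A segment in which $z$ topples either meets one of the first two sets, or $\psi$ varies by at least $t$ along it.
\end{proof}

The \emph{diode} is the following pattern on $Q=[1,4]\times[-1,2]$. Put $b=0$ at $(1,0)$, $(2,0)$, $(2,1)$, $(3,1)$ and $(4,0)$, and $b=1$ at $(3,0)$. Call the other ten vertices \emph{walls}. Order them arbitrarily, and give each the value $3$ minus the number of later walls adjacent to it. By backward induction, a wall burns exactly when all its neighbors other than later walls have burnt.

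Put $p=(0,0)$ and $p'=(5,0)$. If $p$ burns, so do the six non-walls. Otherwise only $(4,0)$ can burn among them, and only after $p'$. Hence, for the vertices outside $Q$, a diode acts as if $Q$ were deleted and one arc $p'\to p$ were added.

Tile $\Z^2$ by $21\times21$ \emph{cells}. In each cell place a translate of $Q$ and one of its transpose, at distance at least $3$ from each other and from other cells. We observe the cells contained in $\{\sqrt r\le|x|\le r/2\}$ and call their rectangles \emph{slots} $Q_i$. Let $D_i(b)$ indicate a diode in $Q_i$.

For forests, fix a tree on $Q\cup\{p\}$ directed toward $p$. Let $D_i(F)$ indicate that $F$ has this tree on $Q_i$ and that no arrow enters $Q_i$, except possibly from $p'$. A slot is \emph{cut} if its outer boundary meets both $W$ and $W^c$.

\begin{lemma}\label{swap}
The joint law of $(D_i)$ and $W\setminus\bigcup Q_i$ is the same for parking functions and for forests. There are commuting involutions $J_i$ of $\mathcal P$ such that $J_i$ exchanges $D_i$ with $D_i\circ T$, preserves $D_j$ and $D_j\circ T$ for $j\ne i$, and fixes $b$ unless $Q_i$ is cut.
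\end{lemma}

\begin{proof}
For a set $I$ of slots, the objects of either kind with $D_i=1$ for all $i\in I$ correspond to those of the digraph in which these slots are replaced by arcs. The first claim follows from \eqref{count} by inclusion and exclusion.

Given the trace of $W$ on the boundary of $Q_i$, the condition $D_i(b)=1$ prescribes $(W,\gamma)$ on $Q_i$. So does the condition $D_i(Tb)=1$. With either filling, the pair is admissible exactly when its restriction is admissible for the digraph with $Q_i$ replaced by an arc. Let $J_i$ exchange these two fillings and fix all others. They coincide if $Q_i$ is not cut.
\end{proof}

Let $\varepsilon$ be a small constant. For a forest, let the \emph{noisy arrow} $S_x$ be the arrow at $x$ with probability $\varepsilon$ and a uniform neighbor otherwise, independently over $x$. Put $\varepsilon'=(\varepsilon/4)^{32}$. Independently over slots, let $Y_i$ be blank with probability $1-q$, and otherwise a sign with mean $\varepsilon'D_i$.

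The indicator $D_i(F)$ is a product of $32$ indicators of single arrows. Each has an unbiased estimator in terms of $S_x$, bounded by $2/\varepsilon$. We may therefore generate $Y_i$ from the values of $S$ in its cell.

Let $\mu_0$ be the measure $m$ on forests, weighted by the number of neighbors of $0$ outside $W$. It has mass one. Let $\mu_1=4m(\,\cdot\,;z\in W)$. The next two statements hold for small $\varepsilon$ and large $r$. They are proved in Sections \ref{noisy} and \ref{compare}.

\begin{proposition}\label{cut}
For a uniform forest and each slot, $\PP(Q_i\text{ is cut}\mid S)\le r^{-c}$ outside an event of probability $r^{-3}$.
\end{proposition}

\begin{proposition}\label{info}
If $q\ge1/2$, then $\sum_y\min\{\mu_0(Y=y),\mu_1(Y=y)\}\le r^{-c}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Put $U(Y)=\PP(z\in W\mid Y)$ for a uniform forest. Let $\Delta_i$ be the change in $U$ when $Y_i$ is switched from $-1$ to $1$; it depends only on the other observations. Since $\frac d{dq}\E U^2\ge c\sum_i\E\Delta_i^2$, we can choose $q\in[1/2,1]$ with $\sum_i\E\Delta_i^2\le C$.

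For $b\in\mathcal P$, put $\psi(b)=U(Y(b))$, using the same noise for all $b$, and average over the noise. Then $\psi\circ T=\psi\circ\prod_iJ_i$. Enflo's inequality \cite{Enflo} bounds the mean square change of a function between opposite corners of a cube by the sum of its mean square changes in the coordinate directions. With Lemma \ref{swap} and Proposition \ref{cut}, it gives
\[
\E(\psi\circ T-\psi)^2\le\sum_i\E[\Delta_i^2;\ Q_i\text{ is cut}]\le Cr^{-c}.
\]
We have $U(y)\le\mu_1(Y=y)/\mu_0(Y=y)$. Hence the three terms in Lemma \ref{flux} are at most $r^{-c}/t$, $Ct\log r$ and $Cr^{-c}(\log r)/t$. Taking $t$ to be a small negative power of $r$ proves \eqref{goal}.

The \emph{past} of a vertex in a spanning tree rooted at $s$ is the set of its descendants. In the uniform spanning tree of $\Z^2$, it reaches distance $M$ with probability at most $CM^{-1/3}$; see \cite{BM} and \cite[Section 1.2]{BR}. By Lemma \ref{ratio} below, the laws of the arrows in $B(0,L/4)$ are comparable for all boxes containing $V$, so this bound also holds in those boxes for $M\le L/5$.

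Put $M=r^6$. A wave that misses $z$ has a boundary edge on the segment from $0$ to $z$. Adding this edge to its forest makes the wave a past. Therefore $\nu_L(\rad>M)\le r^{-c}+CrM^{-1/3}$.

Finally, the event $\{\rad>M\}$ depends only on the sandpile in $B(0,M+1)$. Under the bijection of \cite[Section 3]{JW}, the sandpile on a finite set is a function of the arrows on the past of that set. Comparability gives
\[
\nu(\rad>M)\le C\nu_L(\rad>M)+CM^2L^{-1/3},
\]
and the theorem follows.
\end{proof}

\section{Noisy spanning forests}\label{noisy}

A \emph{chain} is a finite Markov chain $P$ that is killed almost surely. Write $G=(I-P)^{-1}$ and $Z=\det(I-P)$, and write $Z_A$ for the principal minor on $A$. By the Matrix-Tree Theorem, $Z$ and the entries of $ZG$ are sums of forest weights. They are linear in each row of transition probabilities.

Start from a base chain that moves as simple random walk (SRW) on a set $\Omega$, and observe $S$ on $\Omega$. Given $S$, the forest is that of the chain with rows $(1-\varepsilon)/4+\varepsilon1_{S_x}$, and the law of $S$ is proportional to its determinant $Z(S)$. Forgetting $S_x$ restores the SRW row, while conditioning on $S_x$ changes the base chain. Thus a statement valid for all base chains that are SRW in a box also holds conditionally on $S$ outside that box.

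From now on, constants do not depend on $\varepsilon$ unless we say so. The symbol $o(1)$ refers to $\varepsilon\to0$, uniformly in the scale and the base chain, with ratios of radii fixed.

For concentric boxes $B\subset B'$, let $K$ be the exit distribution from $B'$, started on the inner boundary of $B$. Let $H$ be the entrance distribution to $B$, started on the outer boundary of $B'$, and put $e=1-H1$. Taking Schur complements gives
\begin{equation}\label{schur}
Z=Z_{B'}\,\frac{Z_{B^c}}{Z_{B'\setminus B}}\,\det(I-HK).
\end{equation}

\begin{lemma}\label{ratio}
Suppose that $e$ and each column of $H$ vary by at most a bounded factor. Then $\det(I-HK)\asymp\max e$ for every stochastic $K$. If the entries of $HK$ and $e$ change by factors $1+o(1)$, so does the determinant.
\end{lemma}

\begin{proof}
Let $\lambda$ be the Perron eigenvalue of $N=HK$ and $\pi$ its left probability eigenvector, so that $1-\lambda=\pi e$. The Doob transform of $N$ has comparable rows. Doeblin's estimate gives $|\operatorname{tr}N^k-\lambda^k|\le C(1-c)^k$, and shows that the normalized rows of $N^k$ are $(1+O((1-c)^k))\pi$. Both claims follow from
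\[
\log\det(I-N)=\log(1-\lambda)-\sum_{k\ge1}\frac{\operatorname{tr}N^k-\lambda^k}k.\qedhere
\]
\end{proof}

The hypothesis holds whenever Harnack's inequality holds along the boundary of $B'$. In that case $Z/Z_{B'}$ depends on the rows inside $B$ only through a bounded factor.

In the next lemma each $S_x$, $x\in\Omega$, is revealed independently with probability $\theta$, and the other rows stay SRW. Let $u=Gf$, where $f\ge0$ is fixed and vanishes on $\Omega$. Let $X=\sum a(y)u(y)$ for a probability vector $a$, and put $\mathcal E(x)=\sum_yP(x,y)(u(y)-u(x))^2$. The subscript $0$ refers to the base chain.

\begin{lemma}\label{stein}
Let $\phi$ be increasing, with $\phi'(t)\asymp\phi'(t')$ for $t\asymp t'$. Then
\[
\E[(X-X_0)\phi(X)]\asymp\theta\varepsilon^2\,\E\Big[\phi'(X)\sum_{x\in\Omega}G_0(a,x)G(a,x)\mathcal E(x)\Big].
\]
\end{lemma}

\begin{proof}
Put $\xi=(P-P_0)u$, so that $X-X_0=\sum_xG_0(a,x)\xi(x)$. Let a superscript $\circ$ mean that row $x$ is reset to SRW. The rank-one resolvent formulas give
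\[
u-u^\circ=G^\circ(\cdot,x)\xi(x),\qquad Z\xi(x)=Z^\circ(P-P_0)u^\circ(x).
\]
Given the other rows, $\xi(x)$ therefore has mean zero and second moment of order $\theta\varepsilon^2\mathcal E^\circ(x)$. So $\phi(X)$ may be replaced by $\phi(X)-\phi(X^\circ)$ in the term of $x$. Resetting a row changes $Z$, $X$ and $G$ by bounded factors. The same is true of $\mathcal E(x)$, because $0\le G^\circ(x,x)-G^\circ(y,x)\le4$ for neighbors $y$ of $x$.
\end{proof}

A nearest-neighbor chain is \emph{$\eta$-regular} in a box if, from every starting point, its path up to exit is within $\eta$ of that of SRW. We use the Prokhorov distance on curves modulo parametrization, with the box scaled to unit size. An annulus is $\eta$-regular if the chain that follows $S$ there, and is SRW elsewhere, is $\eta$-regular in the enclosing box. \emph{Regular} means $\eta_0$-regular for a small constant $\eta_0$. Put $A(x,R)=B(x,R)\setminus B(x,R/30)$.

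A regular chain follows any fixed tube, and so makes loops around an annulus, with probability at least $c$. It thus hits any given path across the annulus with probability at least $c$. The maximum principle supplies such paths in the level sets of a harmonic function. Consequently Harnack's inequality holds in the interior, and oscillations shrink by a factor $1-c$ across a regular annulus.

\begin{lemma}\label{regular}
If the base chain is SRW on $B(3R)$ and $\Omega\subset B(R)$, then with probability $1-o(1)$ the chain given by $S$ is $o(1)$-regular in $B(R)$.
\end{lemma}

\begin{proof}
Assume that at radii up to $R/10$, regularity fails with probability at most $\eta_0$. We deduce the conclusion at radius $R$, uniformly. For small $\varepsilon$ this also closes the induction. For bounded $R$ the conclusion is clear.

By Lemma \ref{ratio}, we may take the base chain to be SRW killed outside $B(2R)$. Let $u$ be the harmonic extension of one of the polynomials $y_1$, $y_2$, $y_1y_2$, $y_1^2-y_2^2$, evaluated at $y/R$. Divide $B(R)$ into $O(10^{4n})$ squares of side $100^{-n-1}R$. Surround each by $n$ annuli of the form $A(y,10^{1-2j}R)$. By successive conditioning, at least half are regular, except with probability $(2\sqrt{\eta_0})^n\le10^{-5n}$. So for large $n$, with high probability $u$ has small oscillation on every square.

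The sum $\sum_xG(a,x)\mathcal E(x)$ is bounded, as it is the expected quadratic variation of a bounded martingale. By Lemma \ref{stein}, the average of $u-u_0$ on a square has second moment at most $C(n)\varepsilon^2$. Hence $u$ is uniformly close to the polynomial.

The extensions of $y_1,y_2$ now give a martingale with small jumps that stays close to the walk. Parametrize it by quadratic variation. In any limit, the other two polynomials are also martingales, so the limit is Brownian motion by L\'evy's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
There are at least $c\log r$ annuli $A(x,100^j)$ around the slot with radius at most $\sqrt r/10$. For small $\varepsilon$, half of them are regular, except with probability $r^{-3}$. Given $S$, run Wilson's algorithm \cite{Wilson} from two boundary vertices of the slot. The second walk hits the first branch with probability at least $c$ in each regular annulus.
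\end{proof}

\begin{lemma}\label{screen}
Let $\mathcal A$ be a concentric box or annulus lying well inside $B$ or well outside $B'$. Suppose that two chains differ only on $\mathcal A$. Suppose also that both agree with $o(1)$-regular chains on a neighborhood of $\mathcal A$, of $B'\setminus B$, and of the region between them. Then their values of $K$, $H$, $e$ and $\det(I-HK)$ agree up to factors $1+o(1)$.
\end{lemma}

\begin{proof}
Let $u,u'$ be corresponding columns, extended harmonically and scaled so that $\max_{\mathcal A}(u+u')=1$. Near $\mathcal A$ they are bounded and asymptotically equicontinuous. So on $\mathcal A$, the function $u-u'$ is within $o(1)$ of its mean at the exit from a neighborhood of $\mathcal A$. It is harmonic off $\mathcal A$, and after this exit the walk is absorbed before returning to $\mathcal A$ with probability at least $c$. Hence $\max_{\mathcal A}|u-u'|=o(1)$. Harnack's inequality and the maximum principle make this a relative bound everywhere. Now apply Lemma \ref{ratio}.
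\end{proof}

Condition on $S$ outside a box lying well inside $B$, and suppose that the surrounding annulus is $o(1)$-regular. By \eqref{schur}, the law of $S$ in the box is comparable to the local law proportional to $Z_{B'}$. Its density is constant up to $1+o(1)$ on the $o(1)$-regular configurations. We call this \emph{screening}. Thus $S$ is Markov across an annulus, up to $o(1)$ in total variation. Leaving the annulus unobserved shows that its two sides are also independent up to $o(1)$.

Each $\mu_h$ is a multiple of the forest measure of a chain. For $\mu_0$ the chain is SRW killed at $s$. For $\mu_1$ it is SRW killed at $0$, with a jump from $s$ to $z$. We can now prove the analogue of Proposition \ref{info} for arrows.

\begin{lemma}\label{arrows}
Let $\Sigma$ reveal each $S_x$ in the observed cells with probability $\theta>0$. Then $\sum_\sigma\sqrt{\mu_0(\Sigma=\sigma)\mu_1(\Sigma=\sigma)}\le r^{-c(\theta,\varepsilon)}$ for large $r$.
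\end{lemma}

\begin{proof}
Work under $\mu_0$, and put $u=G(\cdot,0)$. The likelihood ratio is $X=u(z)$, which is $O(\log r)$ before any observation. Observe successively the annuli $A=\{\rho\le|x|\le5\rho\}$, multiplying $\rho$ by $100$ each time and keeping $\rho\le r/40$. Further observations only decrease $\E\sqrt X$. So it suffices to show that at each step
\[
2X_0-2\sqrt{X_0}\,\E\sqrt X=\E(\sqrt X-\sqrt{X_0})^2\ge c\theta\varepsilon^2X_0.
\]

Put $\kappa=\min_AG_0(z,\cdot)$ and $\delta=\max_{|x|=2\rho}u-\min_{|x|=3\rho}u$. Let $N$ be the expected number of excursions of the walk from radius $3\rho$ to radius $8\rho$, when it starts at $z$. Each excursion spends expected time at least $c\rho^2$ beyond radius $6\rho$. Since $\E G=G_0$, Harnack's inequality for $G_0(z,\cdot)$ gives $\E N\le C\kappa$.

With probability at least $0.9$, all boxes of a fixed finite cover of the region by small overlapping boxes are regular. The Green function at $0$ of the walk stopped at radius $3\rho$ is at most $\delta$ at radius $2\rho$. Each excursion crosses between these radii a bounded number of times on average, so $X\le CN\delta$.

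There is a path from radius $2\rho$ to $0$ on which $u$ is at least the maximum defining $\delta$. There is also a path from radius $3\rho$ to $s$ on which $u$ is at most the minimum. An excursion hits both before leaving $A$ with probability at least $c$. By Doob's inequality, its expected quadratic variation in $A$ is at least $c\delta^2$. So with probability at least $3/4$,
\[
\sum_{x\in A}G_0(z,x)G(z,x)\mathcal E(x)\ge c\kappa N\delta^2\ge c\kappa X^2/N\ge cX^2.
\]
If $\PP(X<X_0/2)\ge1/4$, we are done. Otherwise apply Lemma \ref{stein} with $\phi(t)=(\sqrt t-\sqrt{X_0})/(\sqrt t+\sqrt{X_0})$.
\end{proof}

\section{Conditional mixing}\label{mixing}

Given diode observations, the forest is no longer that of a chain. In this section we show that $S$ still mixes.

Here $Y$ may consist of any random functions of the restrictions of $S$ to single cells. It may in particular reveal a cell or leave it blank. Boxes are rounded to unions of cells. Let $\beta(X;X'\mid Y)$ be the mean total variation distance between the conditional joint law of $X,X'$ and the product of its marginals.

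We use an elementary fact about three random variables $a,m,b$. Call a value of $a$ or $b$ \emph{typical} if conditioning on it changes the law of $m$ by at most $0.1$ in total variation. Suppose that $\PP(a,m,b)\ge\kappa\PP(m)\PP(a\mid m)\PP(b\mid m)$ for a set of $m$ of probability at least $0.9$. Then
\begin{equation}\label{minor}
\PP(a,b)\ge\tfrac\kappa8\PP(a)\PP(b)\quad\text{for typical }a,b.
\end{equation}
Indeed, $\PP(m\mid a)\ge\PP(m)/2$ outside a set of $m$ of probability $0.2$, and likewise for $b$.

\begin{proposition}\label{mix}
If the base chain is SRW on $B(10R)$, then $\beta(S_{B(R)};S_{B(2R)^c}\mid Y)=o(1)$, uniformly in the choice of $Y$.
\end{proposition}

\begin{proof}
Fix a small $\delta$. We prove the bound $\delta$ by induction on $R$, the case of bounded $R$ being clear. Divide $B(2R)\setminus B(R)$ into $6n+1$ rings. These form $n$ groups of five, with single rings separating the groups and at both ends.

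The coefficient $\beta$ is subadditive when blocks are revealed one at a time. Cover a ring by $O(n^2)$ blocks of radius $R/(100n)$. The induction hypothesis then bounds $\beta$ by $Cn^2\delta$ for any two nonadjacent rings. By screening, we may replace the sequence of rings, with the inside and the outside, by a Markov chain at a cost of $o(1)$.

In a group, let $a,m,b$ be the values of $S$ on rings $1,3,5$. Compute their probabilities given only the part of $Y$ in rings $2,3,4$. Call the group \emph{closed} if $a,b$ are typical and $\PP(a,b)\le2\PP(a)\PP(b)$. This fails with probability at most $Cn^2\delta+o(1)$, and different groups are independent up to $o(1)$.

If $a,b$ are typical, mark the group with probability $\PP(a)\PP(b)/(8\PP(a,b))$. This number is at most $1$ by \eqref{minor}, and at least $1/16$ for a closed group. After the three middle rings are summed out, the weight of a marked group factors into an inner part and an outer part.

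Take two independent samples given $Y$. Exchanging their inner parts at the outermost group marked in both preserves their law. So $\beta$ is at most the probability that no such group exists. Unless one sample has $n/3$ groups that are not closed, at least $n/3$ groups are closed in both. Hence
\[
\beta\le2^{n+1}(Cn^2\delta)^{n/3}+(255/256)^{n/3}+o(1).
\]
For $n$ a large multiple of $\log(1/\delta)$ and $\delta$ small, this is less than $\delta$.
\end{proof}

We also need a version of the exchange with no additive error.

\begin{lemma}\label{closed}
Let the base chain be SRW on $B(10^3\rho)$, and consider the rings $B(2^j\rho)\setminus B(2^{j-1}\rho)$, $1\le j\le5$. There is an event of probability $1-o(1)$, determined by $S$ and $Y$ on these rings, with the following property. Fix $Y$ on the three middle rings and sum out $S$ there. Let $w(I,O)$ be the resulting weight of the inner and outer configurations. If $(I,O)$ and $(I',O')$ both satisfy the event, then
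\[
w(I,O)w(I',O')\le Cw(I,O')w(I',O).
\]
The two outer configurations may have different base chains outside $B(10^3\rho)$.
\end{lemma}

\begin{proof}
Compute probabilities for SRW killed outside $B(10^3\rho)$, given $Y$ on the middle rings. Require that the group be closed, that $a,b$ be regular, and that $m$ be regular with probability at least $0.9$. By Proposition \ref{mix} and Lemmas \ref{ratio} and \ref{regular}, this has probability $1-o(1)$ for every base chain.

Lemma \ref{ratio} in ring $3$ gives the hypothesis of \eqref{minor}. So $\PP(a,b)\ge c\PP(a)\PP(b)$ for all four pairs, and the reverse bound holds for the two original pairs. Lemma \ref{ratio} in rings $1$ and $5$ gives $w(I,O)\asymp f(I)\PP(a,b)g(O)$ for some functions $f,g$.
\end{proof}

\section{Diodes and noisy arrows}\label{compare}

We now show that a diode carries a fixed fraction of the information in an arrow. Choose $(h,F)$, $h\in\{0,1\}$, with probability proportional to $\mu_h(F)$. Let $Y$ consist of the diode observations at rate $q$, together with $S_x$ revealed at rate $\theta$ in the observed cells.

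An \emph{insert} in a box replaces its rows by arbitrary transitions within the box or to its outer boundary, such that the box is left almost surely. For a kernel $\delta$, put $\|\delta\|=\sum_{y'}\max_y|\delta(y,y')|$.

\begin{lemma}\label{linear}
Let $\Phi(K)$ be a linear combination of functions $\det(I-HK)$, with $|\Phi|\le n$ on stochastic kernels. Let $K_0$ be stochastic with comparable rows. If $\delta$ is small and has zero row sums, then
\[
\Phi(K_0+\delta)=\Phi(K_0)+\Phi'(\delta)+O(n\|\delta\|^2),
\]
where $\Phi'$ is linear and $|\Phi'(\delta)|\le Cn\|\delta\|$.
\end{lemma}

\begin{proof}
Let $\pi$ be a row of $K_0$. Splitting the columns of $\delta$ into positive and negative parts, write $\delta=\sum t_if_i\otimes(1_{y_i}-\pi)$, where $0\le f_i\le1$ and $\sum|t_i|\le2\|\delta\|$. Then $\Phi$ is affine in each $t_i$. It is bounded by $n$ when $t\ge0$ and $\sum t_i\le c$, because the kernel is then stochastic. Finite differences bound its coefficients of degree $k$ by $n(2k/c)^k$. So the terms of degree $k$ total at most $n(4k\|\delta\|/c)^k/k!$.
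\end{proof}

\begin{lemma}\label{dipole}
Take SRW on $B(R/2)\subset B(R)$, and an insert $\iota$ in $B(\rho)$ with $\rho\le R/20$. There is $d(\iota)\in\mathbb R^2$ with $|d(\iota)|\le C\rho$ and
\[
\|K_\iota-K_{\rm SRW}-(d_1(\iota)K_1+d_2(\iota)K_2)/R\|\le C(\rho/R)^2.
\]
Here $K_1,K_2$ have bounded norm and zero row sums, and do not depend on $\iota$.

For large $\rho$, there are inserts whose vectors $d$ lie along either axis and have length at least $c\rho$. For the two diodes, $d$ converges as $R\to\infty$ to nonzero vectors along the two axes.
\end{lemma}

\begin{proof}
Center the boxes at $0$. Let $f$ be harmonic for SRW, and let $f+w$ be harmonic for the insert, with the same boundary values. Let $\omega$ be the oscillation of $f$ on $B(3\rho)$. We may suppose that $a=\max|w|=\max w$.

This maximum is attained in $B(\rho)$. The maximum principle for $f+w$ then gives $a-w\le\omega$ at some point of radius $3\rho$. By Harnack's inequality, $a-w\le C\omega$ between radii $2\rho$ and $6\rho$. Cutting off there shows that, outside $B(5\rho)$, the function $w$ is the Green potential of a signed measure on $B(6\rho)$ with variation $O(\omega)$. Its total mass, the \emph{flux}, is linear in $f$. At radius $R/2$, therefore, $w$ equals the flux times $G(\cdot,0)$, up to $O(\omega\rho/R)$.

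Let $d_j$ be the flux for $f=y_j$. Expanding the positive harmonic columns of $K_{\rm SRW}$ to first order at $0$ gives the formula.

For the first example, let all points of $B(\rho/3)$ jump to $(2\rho/3,0)$. Then $d_2=0$ by symmetry. Also, $|d_1|$ is comparable to the value at the target of the harmonic function that vanishes on $B(\rho/3)$ and has boundary values $y_1$. This function is odd, and is at least $y_1-\rho/3$ on the right half.

A diode is viewed as an insert by allowing only the arrows permitted by $D_i$. Let $f_j$ be harmonic on the lattice with $Q$ deleted, with boundary values $y_j$. The added arc produces a flux equal to $f_j(p)-f_j(p')$ times a factor with a positive limit. Up to constants, $f_j$ converges to the harmonic function on $\Z^2\setminus Q$ that stays within a bounded distance of $y_j$, which is unique by recurrence. Under the reflection exchanging $p$ and $p'$, this limit is even for $j=2$. For $j=1$ it is odd, and positive on the right half by the maximum principle.
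\end{proof}

Fix an observed cell $B_0$ with center $x$, and a large constant $\Lambda\ge10^6$, chosen before $\varepsilon$. Put $M_j=10\Lambda^j$ and $B_j=B(x,M_j)$ for $j\le J$, where $J$ is the largest index with $100M_J\le|x|$. Put
\[
A_j=A(x,M_j),\quad\cG_j=\sigma(Y,S_{B_j}),\quad\cY_j=\sigma(Y\text{ outside }B_j),\quad u_j=\E[h\mid\cY_j].
\]
For an insert $\iota$, let $\omega_\iota$ be the factor by which it multiplies the determinant of the chain given by $(h,S)$. Define
\[
U_j(\iota)=\E[h\omega_\iota\mid\cG_j]\big/\E[\omega_\iota\mid\cG_j].
\]
The \emph{tame} inserts at level $j$ are $S$ itself, all inserts that agree with $S$ on $A_j$ if $j\ge1$ and $A_j$ is regular, and the two diodes if $j=0$. For each of them, $\omega_\iota$ is comparable to a $\cG_j$-measurable number, by Lemma \ref{ratio}.

For $1\le j<J$, let $n_j$ be the supremum of $|U_j(\iota)-u_j|$ over tame inserts if $A_j$ is regular, and $0$ otherwise. It depends only on $\cY_j$ and on $S$ in $A_j$. Put $n_J=1$ and
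\[
N_j=\|n_j\|_2,\qquad N_j^*=\max_{i\ge j}\Lambda^{-3(i-j)/2}N_i.
\]
We first check that unlikely local events contribute little to these norms.

\begin{lemma}\label{weight}
Let $t\in[0,1]$ be a function of $S$ and $Y$ in $B_k$, with conditional mean $o(1)$ given $h$ and $S$ outside $B(x,3M_k)$. Let $\bar n$ be the supremum of $|U_k(\iota)-u_k|$ over tame inserts at levels up to $k$. Then
\[
\E\big[\bar n^2(t+\E[t\mid\cY_{k-1}])\big]=o(1)(N_k^*)^2.
\]
\end{lemma}

\begin{proof}
The case $k=J$ is clear. Otherwise take three further samples of $(h,S,Y)$, drawn independently given $\cY_{k-1}$, $\cG_k$ and $\cY_k$ respectively. Each has the original law, and all share $Y$ outside $B_k$. The two terms involving $t$ are represented by its values in samples $1$ and $2$.

A sample is \emph{good} at level $i$ if $A_i$ is regular and the event of Lemma \ref{closed} holds with $\rho=10^{-5}M_i$. Given the data outside $B(x,3M_i)$, this fails with probability at most $\eta=o(1)$. Let $I>k$ be the first level at which all three samples are good, or $J$ if there is none.

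The difference $U_k(\iota)-u_k$ is the conditional mean of $h^{(2)}-h^{(3)}$, weighted by the bounded density $\omega^{(2)}_\iota/\E[\omega_\iota\mid\cG_k]$. Revealing the samples in $B_I$ gives
\[
\bar n\le C\,\E[n_I^{(2)}+n_I^{(3)}\mid\cG_k,\text{ sample }1].
\]

Let $g\ge0$ be a function of one sample in $B_{i-1}$. On $\{I=i\}$, for $i<J$, Lemma \ref{closed} lets us exchange outer parts so that $n_i$ and $g$ belong to the same sample. For $i=J$ no exchange is needed. Hence $\E[n_i^2g;I=i]$ is at most $CN_i^2$ times the largest conditional mean of $g$ given the data outside $B(x,3M_{i-1})$.

For $i=k+1$, take $g=t$. For larger $i$, some sample fails at a third or more of the intermediate levels; let $g$ indicate this. The total is at most
\[
C(N_k^*)^2\Big(o(1)\Lambda^3+\sum_{l\ge2}(2\Lambda^3)^l\eta^{(l-1)/3}\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{expand}
Let $2\le k\le J$, and compute $d$ with $R=10^{-4}M_k$. There are $\cY_{k-1}$-measurable $u^*\in\mathbb R$ and $w\in\mathbb R^2$, with $|w|\le C\E[n_k\mid\cY_{k-1}]$, such that the following holds. For $i\in\{k-1,k-2\}$ and every tame insert $\iota$ at level $i$,
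\begin{equation}\label{exp}
\E[(h-u^*)\omega_\iota\mid\cG_i]/z_\iota=w\cdot d(\iota)/M_k+\mathrm{err}(\iota),
\end{equation}
where $z_\iota\asymp\omega_\iota$ is $\cG_i$-measurable and
\[
\big\|\sup\nolimits_\iota|\mathrm{err}(\iota)|\big\|_2\le(C\Lambda^{-2(k-i)}+o(1))N_k^*.
\]
The constants do not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Put $j=k-1$. Let $\hat\iota$ equal $\iota$ in $B_i$ and SRW in the rest of $B(R)$, and put $z_\iota=Z_{B(R)}(\hat\iota)/Z_{B(R)}(\hat S)$. Suppose first that $A_k$ is regular. Suppose also that $S$, and its versions with SRW on $B(R)\setminus B_i$ or on $B(R)$, are $o(1)$-regular in $B(4R)$.

As functions of the insert, $\E[\omega_\iota\mid\cG_k]$ and $\E[(h-u_k)\omega_\iota\mid\cG_k]$ are linear combinations of determinants. The second is bounded by $n_k$ times the first. After division by $Z_{B'}$, they have the form required in Lemma \ref{linear}, and the first is comparable to a constant.

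Lemmas \ref{screen} and \ref{linear} for $B(2R)\subset B(3R)$ give $U_k(\iota)=U_k(\hat\iota)+o(1)n_k$. Up to a factor $1+o(1)$, they also show that $\omega_\iota/\omega_{\hat\iota}$ is $\cG_k$-measurable. To the same accuracy this ratio does not depend on $\iota$, by Lemma \ref{screen} for boxes with boundaries in $A_i$. (For $i=0$ this is immediate, as only boundedly many rows change, each by $O(\varepsilon)$.)

Now apply Lemmas \ref{linear} and \ref{dipole} for $B(R/2)\subset B(R)$. We normalize using $\omega_S=1$ and $\|K_{\hat S}-K_{\rm SRW}\|=o(1)$. With $\kappa=\Lambda^{-2(k-i)}+o(1)$, this gives
\begin{align*}
\E[\omega_\iota\mid\cG_k]/z_\iota&=1+v'\cdot d(\iota)/M_k+O(\kappa),\\
\E[(h-u_k)\omega_\iota\mid\cG_k]/z_\iota&=a+v\cdot d(\iota)/M_k+O(\kappa n_k).
\end{align*}
The coefficients satisfy $|a|,|v|\le Cn_k$ and $|v'|\le C$, and depend only on $\cY_k$ and on $S$ outside $B(R)$. Set them to zero when these data violate our assumptions. Put
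\[
\bar a=\E[a\mid\cY_j],\qquad u^*=u_k+\bar a,\qquad w=\E[v-\bar av'\mid\cY_j].
\]

It remains to average given $\cG_i$. Consider the law of $S_{B_j}$ given $\cY_j$, $h$ and $S$ outside $B(R)$. By screening and Proposition \ref{mix}, it is within total variation distance $t$ of a $\cY_j$-measurable law, where $t$ is as in Lemma \ref{weight}. For the latter law we take the conditional law given the observations in $B(R)\setminus B_j$, for SRW killed outside $B(10R)$. Set $t=1$ wherever our regularity assumptions fail.

Let $X$ be a function of $\cY_j$ and of $S$ outside $B(R)$, with $\E[X\mid\cY_j]=0$. The Cauchy--Schwarz inequality gives
\[
\|\E[X\mid\cG_j]\|_2^2\le4\,\E\big[X^2(t+\E[t\mid\cY_j])\big].
\]
By Lemma \ref{weight}, the conditional means of $a-\bar a$ and $v-\bar av'$ given $\cG_i$ are therefore $0$ and $w$, up to $o(1)N_k^*$ in $L^2$. The same lemma bounds the contribution of the irregular configurations.
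\end{proof}

\begin{lemma}\label{influence}
Let $D,D'$ be the diode indicators in $B_0$. For large $\Lambda$ and then small $\varepsilon$,
\[
\|\E[h\mid\cG_0]-u_0\|_2\le C_\Lambda\big(\|\operatorname{Cov}(h,D\mid\cY_0)\|_2+\|\operatorname{Cov}(h,D'\mid\cY_0)\|_2+|x|^{-3/2}\big).
\]
\end{lemma}

\begin{proof}
Suppose that $N_j^*=N_j$ for some $1\le j<J$, and apply Lemma \ref{expand} with $k=j+1$. Then $N_k^*\le\Lambda^{3/2}N_j$. Since $u_j=\E[U_j(S)\mid\cY_j]$, equation \eqref{exp} at level $j$ gives
\[
N_j\le C\|w\|_2/\Lambda+C\Lambda^{-2}N_k^*,\quad\text{so}\quad\|w\|_2\ge c\Lambda N_j.
\]

If $j\ge2$, use \eqref{exp} at level $j-1$ to compare $S$ with the two jump inserts of Lemma \ref{dipole}. By Lemmas \ref{screen} and \ref{weight}, replacing the remaining rows of $S$ by SRW when computing $d$ only changes the error term. We obtain
\[
N_{j-1}\ge c\Lambda^{-2}\|w\|_2-C\Lambda^{-4}N_k^*\ge\Lambda^{-3/2}N_j.
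\]
Thus $N_{j-1}^*=N_{j-1}$, and we can continue down to $j=1$.

For $j=1$, use \eqref{exp} at level $0$. The probability of a diode given $(h,S)$ is $\omega_\iota$ times a function of $S_{B_0}$. This function, $z_\iota$ and $d(\iota)$ are all within $o(1)$ of their SRW values. Taking $\iota=S$ shows that $u_0-u^*$ has the size of the error term. Averaging given $\cY_0$ and using Lemma \ref{dipole}, we find that the two covariance norms add up to at least
\[
c\Lambda^{-2}\|w\|_2-C\Lambda^{-4}N_2^*\ge cN_1^*/\Lambda.
\]

If no $j$ as above exists, then $N_1^*=\Lambda^{-3(J-1)/2}\le C_\Lambda|x|^{-3/2}$. In either case the left side of the lemma is at most $2N_1^*$, since $A_1$ is always regular for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{info}]
Fix $\Lambda$ and $\varepsilon$, on which constants may now depend. Put $f(q,\theta)=\E\operatorname{Var}(h\mid Y)$. The derivative $-\partial_\theta f$ is the sum, over observed sites, of the decrease in $f$ caused by revealing that site. The derivative $-\partial_qf$ is the corresponding sum over slots.

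A cell contributes at most $C\|\E[h\mid\cG_0]-u_0\|_2^2$ to the first sum. If $q,\theta\le1/2$, the other observations in a slot's cell are all blank with probability at least $c$. So the slot contributes at least $c\|\operatorname{Cov}(h,D\mid\cY_0)\|_2^2$ to the second sum. By Lemma \ref{influence}, there is $C_1\ge1$ with
\[
-\partial_\theta f\le-C_1\partial_qf+C\sum_{|x|\ge\sqrt r}|x|^{-3}.
\]
Put $\theta_0=1/(2C_1)$, and integrate along the segment from $(0,\theta_0)$ to $(1/2,0)$. With Lemma \ref{arrows}, this gives, for $q\ge1/2$,
\[
f(q,0)\le f(1/2,0)\le f(0,\theta_0)+Cr^{-1/2}\le Cr^{-c}.
\]
The sum in Proposition \ref{info} is at most $2f(q,0)$ times the mass of $\mu_0+\mu_1$, which is $O(\log r)$.
\end{proof}

\end{document}
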